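\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Stationary measures in a half-space]{Classification of the stationary measures of the\\ half-space KPZ equation and directed polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

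\begin{abstract}
We study the KPZ equation on the half-line and the half-space log-gamma polymer, with an arbitrary boundary parameter. Barraquand and Corwin constructed a one-parameter family of stationary measures for each model and conjectured that it contains all the extremal ones. We prove this conjecture, with no assumption on the growth or the moments of the stationary measure. We also prove the one force--one solution principle in all three phases, including the lines that separate them. For half-space polymers with general i.i.d.\ weights, we show that there is at most one ergodic stationary measure with a given finite mean.
\end{abstract}
\maketitle

\section{Introduction}

{\sl Directed polymers in a half-space} go back to Kardar's 1985 study \cite{Kar-85} of an interface that is attracted to a wall while it wanders in a disordered medium. In the continuum, the free energy of such a polymer solves the Kardar--Parisi--Zhang (KPZ) equation \cite{KPZ-86} on the half-line,
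\begin{equation}\label{kpz}
\partial_th=\tfrac12\partial_{xx}h+\tfrac12(\partial_xh)^2+\xi\quad(x>0),\qquad \partial_xh(t,0)=u,
\end{equation}
where $\xi$ is space-time white noise. This is a basic example of a growth process driven from its boundary. Its long-time behavior is decided by a competition between the wall, through $u$, and the slope of the initial condition at infinity. Liggett \cite{Lig-75} found the prototype of the resulting phase diagram in the asymmetric exclusion process.

A family of stationary measures for the increments of \eqref{kpz} was predicted by Barraquand and Le Doussal \cite{BL-22}. Barraquand and Corwin \cite{BC-23} proved that these measures are stationary and constructed their analogues for the half-space log-gamma polymer. They conjectured that, in both models, there are no other extremal stationary measures. They also conjectured which measure attracts a solution of \eqref{kpz} with a given initial slope.

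The corresponding questions have been answered in other geometries. On a bounded interval the stationary measure of the KPZ equation was constructed in \cite{CK-24} and shown to be unique in \cite{KM-22,Par-22}. On the whole line the classification comes from \cite{JRS-22} and \cite{DS-24}. In a half-space, the closest earlier work is by Das, Sorensen, and Yang \cite{DSY-26}, who obtained the classification and the one force--one solution principle for geometric last-passage percolation, an exactly solvable model at zero temperature. At positive temperature, the increments of the point-to-point log-gamma free energy were studied in \cite{DZ-24,DSe-25}. Dauvergne and Zhang \cite{DZh-26} constructed jointly stationary measures for several half-space models, among them the log-gamma polymer, and left open their uniqueness and the construction of the Busemann functions.

Here we prove the conjecture of Barraquand and Corwin for both the KPZ equation and the log-gamma polymer. Solutions started in the distant past converge in probability to a function of the noise, and this also gives the uniqueness of jointly stationary measures with prescribed extremal marginals. The method makes no use of exact formulas for the dynamics, and we apply it to prove a uniqueness theorem for general i.i.d.\ weights as well.\smallskip

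One step of the proof adapts an idea from the work of Janjigian and Rassoul-Agha \cite{JR-20a} on shift-invariant polymers on $\Z^2$, which builds on a queueing argument of Chang \cite{Cha-94}. Their update map preserves order and conserves the spatial mean. The distance between two solutions can therefore be bounded by a difference of means, and at positive temperature no discrepancy between them goes undetected. A half-space has no spatial shift, so we use the time shift instead. The conserved quantity is then the rate at which the free energy grows at the wall. For two ordered stationary solutions, the difference of these rates is the mean of a nonnegative variable that controls the distance between the solutions (Proposition \ref{prop:key}). This replaces fluctuation estimates at the critical slope, where the direction of the polymer no longer identifies the solution.

To put solutions in order we use the crossing of paths, as in \cite{CP-12,GRSY-15}. For general weights we use instead a coalescence argument in the spirit of \cite{LN-96,JR-20b}.\smallskip

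The models are defined in Section \ref{sec:setting} and the results are stated in Section \ref{sec:results}. Section \ref{sec:prelims} collects the facts we need about the two models. Section \ref{sec:aux} compares solutions that are driven by the same noise, and Section \ref{sec:proofs} proves the theorems.

\section{Setting}\label{sec:setting}

Both models are linear evolutions on a space $\X$, with time in a set $\T$, given by random kernels $K_{s,t}(x,y)$, $s<t$. We write
\[(fK_{s,t})(y)=\int_\X f(x)K_{s,t}(x,y)\,dx,\]
where $dx$ is Lebesgue measure if $\X=\R_+=[0,\infty)$ and counting measure if $\X=\Z_+$.

\subsection{The KPZ equation on the half-line}
Here $\X=\R_+$ and $\T=\R$. Fix $u\in\R$ and let $A=u-\frac12$. As in \cite{CS-18,Par-19,BC-23}, the solution of \eqref{kpz} is $h=\log Z$, where
\[\partial_tZ=\tfrac12\partial_{xx}Z+Z\xi,\qquad \partial_xZ(t,0)=AZ(t,0).\]
With $\varphi_t$ the centered Gaussian density of variance $t$, the heat kernel for this boundary condition is
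\begin{equation}\label{robin}
p_t(x,y)=\varphi_t(x-y)+\varphi_t(x+y)-2A\int_0^\infty e^{-Ar}\varphi_t(x+y+r)\,dr.
\end{equation}
The {\sl Green's function} is the chaos series
\begin{equation}\label{chaos}
K_{s,t}(x,y)=\sum_{k\ge0}\int_{s<t_1<\dots<t_k<t}\int_{\R_+^k}\prod_{i=0}^kp_{t_{i+1}-t_i}(y_i,y_{i+1})\prod_{i=1}^k\xi(dt_i,dy_i),
\end{equation}
where $(t_0,y_0)=(s,x)$ and $(t_{k+1},y_{k+1})=(t,y)$. The solution started from $f$ at time $s$ is $fK_{s,t}$. If $f$ is independent of $\xi$ and $\E[f(x)^2]\le Ce^{Cx}$, then this is the usual mild solution.

\subsection{Half-space polymers}
Here $\X=\Z_+$ and $\T=\Z$. Let $\{w_{t,y}:t\in\Z,\,y\in\Z_+\}$ be independent positive weights with integrable logarithms. The {\sl boundary weights} $w_{t,0}$ have one common law, and the {\sl bulk weights} $w_{t,y}$, $y\ge1$, have another. Partition functions evolve by
\begin{equation}\label{rec}
z_t(0)=w_{t,0}z_{t-1}(1),\qquad z_t(y)=w_{t,y}\bigl(z_t(y-1)+z_{t-1}(y+1)\bigr),\quad y\ge1.
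\end{equation}
This is the up-right polymer in the octant $\{(n,m):n\ge m\}$, with $z_t(y)$ the partition function at $(t+y,t)$. Equivalently, $z_t=z_{t-1}K_{t-1,t}$ with
\begin{equation}\label{latticeK}
K_{t-1,t}(x,y)=\one\{1\le x\le y+1\}\prod_{i=x-1}^yw_{t,i}.
\end{equation}
We set $K_{s,t}=K_{s,s+1}\cdots K_{t-1,t}$.

Let $G_b$ denote a gamma variable with shape $b$ and scale $1$, with $G_0=0$. Then $\E[\log G_b]=\psi(b)$ for $b>0$, where $\psi$ is the digamma function. The {\sl log-gamma polymer} with parameters $a>0$ and $u>-a$ has bulk weights distributed as $1/G_{2a}$ and boundary weights distributed as $1/G_{a+u}$.

\subsection{Stationary measures}
Let $\cC$ be the set of continuous functions $f:\X\to(0,\infty)$ with $f(0)=1$, equipped with locally uniform convergence. Write $\bar f=f/f(0)$. We say that $f$ has {\sl slope} $\alpha$ if $x^{-1}\log f(x)\to\alpha$ as $x\to\infty$.

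Let $\mu$ be a probability measure on $\cC$ and let $f\sim\mu$ be independent of the noise. We call $\mu$ {\sl stationary} if, for each $t>0$ in $\T$, the function $fK_{0,t}$ is almost surely finite and continuous and $\overline{fK_{0,t}}\sim\mu$. The extreme points of the set of stationary measures are called {\sl extremal} or {\sl ergodic}. We say that $\mu$ has slope $\alpha$ if $f$ does almost surely, and that $\mu$ has {\sl growth rate} $\Lambda$ if
\[t^{-1}\log(fK_{0,t})(0)\to\Lambda\quad\text{in probability as }t\to\infty.\]

\subsection{The measures of Barraquand and Corwin}
Let $v_0=\min(0,u)$. For the KPZ equation and $v\le v_0$, let $\nu_v$ be the law of
\begin{equation}\label{BCkpz}
f(x)=e^{B_2(x)}\Bigl(1+G_{u-v}\int_0^xe^{B_1(y)-B_2(y)}\,dy\Bigr),
\end{equation}
where $B_1$ and $B_2$ are standard Brownian motions with drifts $-v$ and $v$. For the log-gamma polymer and $-a<v\le v_0$, let $\nu_v$ be the law of
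\begin{equation}\label{BClg}
f(x)=r_2(x)\Bigl(1+G_{u-v}\sum_{y=1}^x\frac{r_1(y)}{r_2(y-1)}\Bigr),
\end{equation}
where $r_1$ and $r_2$ are multiplicative random walks started at $1$, with steps distributed as $1/G_{a+v}$ and $1/G_{a-v}$. In each formula the three random ingredients are independent. We call these values of $v$ {\sl admissible}.

\begin{lemma}[\cite{BC-23}]\label{lm:BC}
In both models, $\nu_v$ is stationary for every admissible $v$.
\end{lemma}

Put $\alpha(v)=-v$ for the KPZ equation and $\alpha(v)=-\psi(a+v)$ for the log-gamma polymer. The {\sl critical slope} is $\alpha_c=\alpha(v_0)$. In both models $v\mapsto\alpha(v)$ is a decreasing bijection from the admissible values onto $[\alpha_c,\infty)$.

\section{Main results}\label{sec:results}

The first result is the classification conjectured in \cite{BC-23}.

\begin{theorem}\label{thm:class}
Consider the KPZ equation on the half-line with $u\in\R$, or the log-gamma polymer with $a>0$ and $u>-a$. Every stationary measure is a mixture of the measures $\nu_v$, $v$ admissible, and these are exactly the extremal stationary measures.
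\end{theorem}

The second result is the one force--one solution principle. It identifies the limit for every initial condition that has a slope.

\begin{theorem}\label{thm:1f1s}
In the setting of Theorem \ref{thm:class}, for each admissible $v$ there is a $\cC$-valued function $\zeta^v$ of the noise up to time $0$, with law $\nu_v$, such that the following hold for every $f\in\cC$. The limits are as $t\to\infty$, locally uniformly in probability.
\begin{enumerate}[label={\rm(\alph*)}]
\item If $f$ has slope $\alpha(v)$ with $v<v_0$, then $\overline{fK_{-t,0}}\to\zeta^v$.
\item If $\limsup_{x\to\infty}x^{-1}\log f(x)\le\alpha_c$, then $\overline{fK_{-t,0}}\to\zeta^{v_0}$.
\end{enumerate}
\end{theorem}

The narrow wedge solution also converges to $\zeta^{v_0}$; see Lemma \ref{lm:wedge}. For \eqref{kpz} the theorem gives the conjectured phase diagram. If $h(0,x)/x\to-v$, then the law of $e^{h(t,\cdot)-h(t,0)}$ converges to
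\[
\begin{cases}
\nu_v&\text{if }v<\min(0,u),\\
\nu_0&\text{if }u\ge0\text{ and }v\ge0,\\
\nu_u&\text{if }u\le\min(0,v).
\end{cases}
\]
In the last case the limit of the height is a Brownian motion with drift $u$. No further hypothesis is needed on the coexistence line $v=u<0$.

Each $\nu_v$ is carried by functions to which Theorem \ref{thm:1f1s} applies (Lemma \ref{lm:family}). Applying the theorem to each coordinate gives the following.

\begin{corollary}
Let $v_1,\dots,v_k$ be admissible. If a probability measure on $\cC^k$ has marginals $\nu_{v_1},\dots,\nu_{v_k}$ and is stationary for $k$ solutions driven by the same noise, then it is the law of $(\zeta^{v_1},\dots,\zeta^{v_k})$.
\end{corollary}

The last result needs no solvability and no regularity of the limiting free energy. It is a half-space counterpart of the uniqueness theorem of \cite{JR-20a}.

\begin{theorem}\label{thm:general}
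Consider the polymer \eqref{rec} with general weights, and fix $m\in\R$. There is at most one ergodic stationary measure under which $\log f(1)$ is integrable and has mean $m$.
\end{theorem}

We do not address which values of $m$ occur for general weights.

\section{Preliminaries}\label{sec:prelims}

From now on, $C$ and $c$ denote positive constants that may change from line to line. Let $x_0=0$ for the KPZ equation and $x_0=1$ on the lattice. For nonnegative functions on $\X$, write
\[f\preceq g\quad\text{if}\quad f(y')g(y)\le f(y)g(y')\ \text{ whenever }y\le y'.\]
For positive functions this says that $g/f$ is nondecreasing. It is thus the order on increments of the free energy.

The next lemma is the half-line version of familiar facts; see \cite{AJRS-22} for the whole line. We include the proof, in which the positivity argument follows \cite{QRV-22}.

\begin{lemma}\label{lm:kernel}
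Fix $r<s<t$ in $\T$. In both models the following hold almost surely.
\begin{enumerate}[label={\rm(\alph*)}]
\item $K_{s,t}$ is continuous and nonnegative. It vanishes if $x<x_0$ and is positive if $x_0\le x\le y+t-s$.
\item $K_{r,t}=K_{r,s}K_{s,t}$.
\item $K_{s,t}(x,\cdot)\preceq K_{s,t}(x',\cdot)$ whenever $x\le x'$.
\item $fK_{s,t}$ is finite and continuous for all $f\in\cC$ with $\limsup x^{-1}\log f(x)<\infty$.
\end{enumerate}
For the KPZ equation, $K_{s,t}$ is positive everywhere and has the same law as its transpose.
\end{lemma}

\begin{proof}
On the lattice, (a), (b), and (d) are clear. The kernel \eqref{latticeK} is a function of $x$ times a function of $y$ times an indicator that satisfies (c). Property (c) passes to products of kernels by \eqref{composition} below.

For the KPZ equation, take $s=0$. Constants may depend on $t$. Since $p$ is symmetric, reversing time in the noise transposes \eqref{chaos}. For times $\tau\le t$, formula \eqref{robin} gives $p_\tau(x,y)\le C\varphi_\tau(x-y)$ and $|\partial_yp_\tau(x,y)|\le C\tau^{-1/2}\varphi_{2\tau}(x-y)$. Hence
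\[|p_\tau(x,y)-p_\tau(x,y')|\le C|y-y'|^{1/4}\tau^{-1/8}\bigl(\varphi_{3\tau}(x-y)+\varphi_{3\tau}(x-y')\bigr).\]
The $k$-th term of the series for $K_{0,\tau}(x,y)$ has $L^2$ norm at most $C^{k+1}\Gamma(\frac{k+1}2)^{-1/2}\varphi_\tau(x-y)$. By hypercontractivity, $\|K_{0,\tau}(x,y)\|_q\le C_q\varphi_\tau(x-y)$ for every $q<\infty$. Apply the Burkholder--Davis--Gundy inequality to
\[K_{0,t}(x,y)=p_t(x,y)+\int_0^t\!\!\int_0^\infty K_{0,\tau}(x,y'')p_{t-\tau}(y'',y)\,\xi(d\tau,dy'').\]
Since $\int_0^t\tau^{-1/2}(t-\tau)^{-3/4}d\tau<\infty$, we get
\[\|K_{0,t}(x,y)-K_{0,t}(x,y')\|_q\le C_q|y-y'|^{1/4}e^{-c(x-y)^2}\quad\text{for }|y-y'|\le1.\]
By transposition the same bound holds in the first variable. Kolmogorov's criterion on unit squares and the Borel--Cantelli lemma give a continuous version for which $|K_{0,t}(x,y)|(1+x+y)^{-1}e^{c(x-y)^2}$ is almost surely bounded, with a smaller $c$. This proves (d).

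Let $(e_j)$ be an orthonormal basis of $L^2(\R)$ made of bounded functions, and let $W_j$ be the Brownian motions $dW_j(\tau)=\int e_j(y)\,\xi(d\tau,dy)$. Here $\xi$ is extended to a white noise on $\R^2$. Let $K^N$ be the conditional expectation of $K$ given $W_1,\dots,W_N$, so that $K^N\to K$ in $L^2$ at each point. Comparing chaos expansions gives the Feynman--Kac formula
\begin{equation}\label{FK}
K_{0,t}^N(x,y)\,dy=E_x\bigl[e^{-A\ell_t}\cE_N(|B|);\,|B_t|\in dy\bigr],
\end{equation}
where $B$ is a Brownian motion, $\ell$ is its local time at $0$, and
\[\cE_N(X)=\exp\sum_{j\le N}\Bigl(\int_0^te_j(X_\tau)\,dW_j(\tau)-\frac12\int_0^te_j(X_\tau)^2\,d\tau\Bigr).\]
Thus $K^N\ge0$, and $K^N$ satisfies (b) by the Markov property. It satisfies (c) by the argument of Karlin and McGregor \cite{KM-59}: two paths whose order is reversed must meet, and exchanging them at their first meeting preserves the product of their weights. These properties pass to $K$ at rational points, and then everywhere by continuity and the Gaussian bound.

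Finally, add to $\xi$ a function $\phi(\tau)e_j(y)$ with $\phi$ bounded. This changes $\cE_N$ by a factor that is bounded above and below, uniformly in $N$ and in the path. So for an open set $O\subset\R_+^2$ the event $\{\inf_OK_{0,t}>0\}$ is almost surely invariant under such shifts. It is therefore a tail event for the coordinates of $\xi$ in an orthonormal basis, and has probability $0$ or $1$. Since $\E[K_{0,t}(x,y)]=p_t(x,y)>0$ and $K_{0,t}$ is continuous, each point has a neighborhood $O$ for which this probability is positive. Countably many of these neighborhoods cover $\R_+^2$.
\end{proof}

Let $K=K_{s,t}$, and let $f,g\ge0$ be such that $fK$ and $gK$ are finite. For $y\le y'$,
\begin{equation}\label{composition}
\begin{split}
&(fK)(y)(gK)(y')-(fK)(y')(gK)(y)\\
&\quad=\iint_{x<x'}\bigl[f(x)g(x')-f(x')g(x)\bigr]\bigl[K(x,y)K(x',y')-K(x,y')K(x',y)\bigr]\,dx\,dx'.
\end{split}
\end{equation}
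So the dynamics preserves the order:
\begin{equation}\label{order}
f\preceq g\ \Longrightarrow\ fK\preceq gK.
\end{equation}
If $f\preceq g$, then $g(0)f\le f(0)g$ pointwise. Integrating against $K(\cdot,0)$ gives the {\sl monotonicity at the wall}:
\begin{equation}\label{wall}
f\preceq g\ \Longrightarrow\ g(0)\,(fK)(0)\le f(0)\,(gK)(0).
\end{equation}
Integrating Lemma \ref{lm:kernel}(c) in $x'$ shows that the {\sl narrow wedge} is the smallest solution:
\begin{equation}\label{smallest}
K(x_0,\cdot)\preceq fK.
\end{equation}

Next we build solutions that exist at all times. Let $\w_n$ be the noise in the time interval $(n-1,n]$. Suppose $\mu$ is preserved by the evolution over one unit of time. Kolmogorov's extension theorem gives a stationary sequence $(\w_n,\bar z_n)_{n\in\Z}$ in which $\bar z_n\sim\mu$ is independent of $(\w_k)_{k>n}$ and $\bar z_{n+1}=\overline{\bar z_nK_{n,n+1}}$. Let $z_n$ be the multiples of $\bar z_n$ determined by
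\[z_0(0)=1\quad\text{and}\quad z_{n+1}=z_nK_{n,n+1}.\]
We call $z$ a {\sl stationary solution} with law $\mu$. If $\T=\R$ and $\mu$ is stationary, we set $z_t=z_{\lfloor t\rfloor}K_{\lfloor t\rfloor,t}$ for $t\notin\Z$. Then $\bar z_t\sim\mu$ is independent of the later noise for every $t$. If $\mu$ has growth rate $\Lambda$, then
\begin{equation}\label{twosided}
t^{-1}\log z_t(0)\to\Lambda\quad\text{in probability, both as }t\to\infty\text{ and as }t\to-\infty.
\end{equation}

Countably many stationary solutions can be put on one probability space by making them conditionally independent given the noise. They are then jointly stationary under integer time shifts. We always use this coupling. We also use two standard facts about the time-one Markov chain \cite{Kif-86}. Each of its invariant measures is a mixture of ergodic ones, and if $\mu$ is ergodic for this chain then so is the sequence $(\w_n,\bar z_n)$.\smallskip

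From here until the proof of Theorem \ref{thm:general}, the model is the KPZ equation or the log-gamma polymer. It is convenient to index by slope. Write $\mu_{\alpha(v)}=\nu_v$ for $v<v_0$, and $\mu_*=\nu_{v_0}$. Define $\lambda$ on $[\alpha_c,\infty)$ by
\[\lambda(\alpha)=\frac{\alpha^2}2-\frac1{24}\quad\text{(KPZ)},\qquad \lambda(\alpha(v))=-\psi(a+v)-\psi(a-v)\quad\text{(log-gamma)},\]
and let $\lambda_c=\lambda(\alpha_c)$.

\begin{lemma}\label{lm:family}
The following hold.
\begin{enumerate}[label={\rm(\alph*)}]
\item $\lambda$ is continuously differentiable and strictly convex, and $\lambda'(\alpha_c)\ge0$.
\item For $\alpha>\alpha_c$, the measure $\mu_\alpha$ has slope $\alpha$ and growth rate $\lambda(\alpha)$.
\item $\mu_*$ has growth rate $\lambda_c$ and a slope $\alpha_*\le\alpha_c$. If $\alpha_*=\alpha_c$, then $\lambda'(\alpha_c)=0$.
\item Under $\mu_\alpha$, $f(1)\to\infty$ in probability as $\alpha\to\infty$.
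\end{enumerate}
\end{lemma}

\begin{proof}
For the log-gamma polymer, $\lambda'(\alpha(v))=1-\psi'(a-v)/\psi'(a+v)$. This vanishes at $v=0$ and is strictly decreasing in $v$. So (a) holds in both models, and $\lambda'(\alpha_c)=0$ if $u\ge0$.

The law of large numbers applied to \eqref{BCkpz} and \eqref{BClg} shows that $\nu_v$ has slope $\alpha(v)$ if $v<u$. If $v=u\le0$, its slope is $u$ for the KPZ equation and $-\psi(a-u)$ for the log-gamma polymer. This equals $\alpha_c$ if $u=0$ and is smaller if $u<0$.

For (d), in the KPZ case $f(1)\ge e^{-R}G_{u+\alpha}\int_0^1e^{\alpha(2y-1)}dy$, where the law of $R$ does not depend on $\alpha$. In the log-gamma case
\begin{equation}\label{f1}
f(1)=\frac{G_{a+v}+G_{u-v}}{G_{a-v}G_{a+v}}
\end{equation}
with three independent gamma variables, and $G_{a+v}\to0$ in probability as $v\to-a$.

It remains to find the growth rates. Let $z$ be a stationary solution with law $\nu_v$, and let $\alpha$ be the slope of $\nu_v$.

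For the log-gamma polymer, $\log z_{n+1}(0)-\log z_n(0)=\log w_{n+1,0}+\log\bar z_n(1)$. By \eqref{f1} this has mean $-\psi(a+v)-\psi(a-v)$. By the ergodic theorem, $n^{-1}\log z_n(0)$ converges to a shift-invariant variable with that mean. Since $K_{0,n}(x,0)=0$ for $x>n$, the limit does not change if $z_0(x)$ is replaced by $e^{\alpha x}$. So the limit is an invariant function of the i.i.d.\ noise, and hence is constant.

For the KPZ equation we compare with the Green's function $\widehat K$ on the whole line, driven by the same noise. For $L>0$ and $|\beta-\alpha|\le1$, let
\[U_t=\int_0^\infty e^{\beta x}K_{0,t}(x,Lt)\,dx,\qquad \widehat U_t=\int_\R e^{\beta x}\widehat K_{0,t}(x,Lt)\,dx.\]
The process $x\mapsto\widehat K_{0,t}(x,y)/\varphi_t(x-y)$ is stationary \cite{ACQ-11}. Hence $\widehat U_t$ has the law of $e^{\beta Lt+\beta^2t/2}\int\widehat K_{0,t}(x,0)\,dx$. The last integral is the solution with flat initial data, and $t^{-1}$ times its logarithm tends to $-1/24$ in probability \cite{CG-20}. Therefore
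\begin{equation}\label{fullline}
t^{-1}\log\widehat U_t\to\beta L+\beta^2/2-1/24\quad\text{in probability}.
\end{equation}
In \eqref{FK} and its analogue for $\widehat K$, run the path backward from $Lt$. The two integrands agree unless the path hits $0$, and $\E[\cE_N]=1$ for every path. Letting $N\to\infty$ and using the strong Markov property at the hitting time $\tau_0$,
\[\E|U_t-\widehat U_t|\le2E_{Lt}\bigl[e^{|\beta||B_t|+|A|\ell_t};\,\tau_0\le t\bigr]\le Ce^{-L^2t/2+Ct},\]
where $C$ does not depend on $L$ or $\beta$. Fix $L$ so large that this error is exponentially smaller than $\widehat U_t$ for all $|\beta-\alpha|\le1$. Then \eqref{fullline} holds for $U_t$.

For each $\e>0$, $z_0(x)$ lies between random multiples of $e^{(\alpha-\e)x}$ and $e^{(\alpha+\e)x}$. So $t^{-1}\log z_t(Lt)\to\alpha L+\alpha^2/2-1/24$ in probability. Since $\bar z_t\sim\nu_v$, we also have $t^{-1}\log\bar z_t(Lt)\to\alpha L$. Subtracting gives the growth rate $\alpha^2/2-1/24$. For $\mu_*$, note that $\alpha_*=-\alpha_c$.
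\end{proof}

Let $z^\alpha$ and $z^*$ denote stationary solutions with laws $\mu_\alpha$ and $\mu_*$. Each argument below involves only countably many of them.

\section{Comparison of solutions}\label{sec:aux}

In this section and the next, convergence of random functions on $\X$ means locally uniform convergence in probability.

We start with the form that one step of the argument of \cite{JR-20a} takes in a half-space. Part (a) of the next proposition says that a discrepancy anywhere is eventually seen at the wall. Part (b) says that, on average, the wall sees only the difference of two growth rates.

\begin{proposition}\label{prop:key}
\begin{enumerate}[label={\rm(\alph*)}]
\item Let $f,g\in\cC$ satisfy $f\preceq g$ or $g\preceq f$. Let $Y\in\X$ and let $n\ge Y+1$ be an integer such that $fK_{0,n}$ and $gK_{0,n}$ are finite. Then
\[\sup_{y\le Y}\Bigl|\frac{f(y)}{g(y)}-1\Bigr|\le\frac1q\,\Bigl|\frac{(fK_{0,n})(0)}{(gK_{0,n})(0)}-1\Bigr|,\quad\text{where}\quad q=\frac{\int_{x\ge Y}g(x)K_{0,n}(x,0)\,dx}{(gK_{0,n})(0)}>0.\]
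\item Let $z$ and $z'$ be jointly stationary solutions with $z_0\preceq z_0'$ almost surely. Then the increments of $n\mapsto\log\bigl(z_n'(0)/z_n(0)\bigr)$ are nonnegative and stationary. If $z$ and $z'$ have finite growth rates $\Lambda$ and $\Lambda'$, then
\[\E\Bigl|\log\frac{z_n'(0)}{z_n(0)}\Bigr|=n(\Lambda'-\Lambda),\quad n\in\N.\]
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The function $f/g-1$ has constant sign and nondecreasing absolute value. Integrate it against the probability density proportional to $g(x)K_{0,n}(x,0)$. Lemma \ref{lm:kernel}(a) gives $q>0$.

(b) By stationarity $z_n\preceq z_n'$ for all $n$, so the increments are nonnegative by \eqref{wall}. By the ergodic theorem for nonnegative sequences, their averages converge almost surely to a limit that has the same mean as one increment. That limit is $\Lambda'-\Lambda$.
\end{proof}

To produce ordered solutions we locate the far end of the polymer. A {\sl family} is a collection of random initial conditions $f_t\in\cC$ placed at times $-t$, where $t\to\infty$ through $\T$ or through the integers. Given $\theta>0$ and an integer $s>-t$, set
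\[g_s=\frac{f_tK_{-t,s}}{(f_tK_{-t,0})(0)},\qquad g_s^-=\frac{(f_t\one_{[0,\theta t]})K_{-t,s}}{(f_tK_{-t,0})(0)},\qquad g_s^+=g_s-g_s^-.\]
The dependence on $t$ and $\theta$ is suppressed. The family has {\sl speed at most} $\theta_0$ if $g_s^+\to0$ for all $\theta>\theta_0$ and all $s$. It has {\sl speed at least} $\theta_0$ if $g_s^-\to0$ for all $\theta\in(0,\theta_0)$ and all $s$. It has {\sl speed} $\theta_0$ if both hold.

A stationary solution $z$ defines the family $f_t=\bar z_{-t}$, for which $g_s=z_s$. We then write $z_s^\pm$ for $g_s^\pm$. A function supported in $[0,\theta t]$ is below any function supported in $(\theta t,\infty)$ in the order $\preceq$. So by \eqref{order}, any two families $g$ and $\tilde g$ satisfy, for the same $t$ and $\theta$,
\begin{equation}\label{cross}
g_s^-\preceq\tilde g_s^+.
\end{equation}

\begin{lemma}\label{lm:local}
Let $\alpha,\kappa\in\R$. Suppose that, for every $\e>0$, a family satisfies the following as $t\to\infty$:
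\begin{enumerate}[label={\rm(\roman*)}]
\item the variables $\sup_xf_t(x)e^{-(\alpha+\e)x}$ are tight;
\item $\P\bigl\{(f_tK_{-t,0})(0)\ge e^{(\kappa-\e)t}\bigr\}\to1$.
\end{enumerate}
Let $\beta>\alpha_c$ and $\theta>0$ be such that
\begin{equation}\label{gap}
\lambda(\beta)+(\alpha-\beta)\theta<\kappa.
\end{equation}
Then, for every $s$, we have $g_s^+\to0$ if $\beta>\alpha$ and $g_s^-\to0$ if $\beta<\alpha$.
\end{lemma}

\begin{proof}
Take $0<2\e<|\alpha-\beta|$. The law of $\bar z^\beta_{-t}$ does not depend on $t$ and has slope $\beta$. By (i) there are tight variables $C_t$ such that
\[f_t(x)\le C_te^{(\alpha-\beta+2\e)x}\,z_{-t}^\beta(x)/z_{-t}^\beta(0)\quad\text{for all }x.\]
The exponential is at most $e^{(\alpha-\beta+2\e)\theta t}$ on $\{x>\theta t\}$ if $\beta>\alpha$, and on $\{x\le\theta t\}$ if $\beta<\alpha$. Hence the piece in question is at most
\[\frac{C_te^{(\alpha-\beta+2\e)\theta t}}{z_{-t}^\beta(0)\,(f_tK_{-t,0})(0)}\;z_s^\beta.\]
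By \eqref{twosided}, (ii), and \eqref{gap}, the fraction tends to $0$ in probability if $\e$ is small.\end{proof}

\begin{lemma}\label{lm:speed}
Let $\alpha>\alpha_c$. Then $z^\alpha$ has speed $\lambda'(\alpha)$, and so does the family $f_t=f$ for any $f\in\cC$ with slope $\alpha$. The solution $z^*$ has speed at most $0$.
\end{lemma}

\begin{proof}
For $z^\alpha$, Lemma \ref{lm:local} applies with $\kappa=\lambda(\alpha)$. If $\theta>\lambda'(\alpha)$, then \eqref{gap} holds for $\beta$ slightly larger than $\alpha$. If $\theta<\lambda'(\alpha)$, it holds for $\beta$ slightly smaller.

For $f$, condition (i) is clear. To check (ii) with $\kappa=\lambda(\alpha)$, fix $\theta>\lambda'(\alpha)$ and $\e>0$. With probability tending to one, $f\ge e^{-\e t}\bar z_{-t}^\alpha$ on $[0,\theta t]$ and $z_0^{\alpha,-}(0)\ge\frac12$. On this event $(fK_{-t,0})(0)\ge\frac12e^{-\e t}/z_{-t}^\alpha(0)$, and \eqref{twosided} gives (ii).

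For $z^*$, use Lemma \ref{lm:local} with $\alpha_*$ in place of $\alpha$ and $\kappa=\lambda_c$. By Lemma \ref{lm:family}(c), for any $\theta>0$ inequality \eqref{gap} holds when $\beta$ is slightly larger than $\alpha_c$.
\end{proof}

\begin{lemma}\label{lm:sandwich}
Let $\beta>\alpha_c$. If a family has speed at most $\theta_0<\lambda'(\beta)$, then $\max(g_0-z_0^\beta,0)\to0$. If it has speed at least $\theta_0>\lambda'(\beta)$, then $\max(z_0^\beta-g_0,0)\to0$.
\end{lemma}

\begin{proof}
Take $\theta$ strictly between $\theta_0$ and $\lambda'(\beta)$. Recall that $g_0(0)=z_0^\beta(0)=1$. In the first case \eqref{cross} gives $g_0^-(y)z_0^{\beta,+}(0)\le z_0^\beta(y)$, while $g_0^+\to0$ and $z_0^{\beta,+}(0)\to1$. In the second case it gives $z_0^{\beta,-}(y)g_0^+(0)\le g_0(y)$, while $z_0^{\beta,-}\to z_0^\beta$ and $g_0^+(0)\to1$.
\end{proof}

\begin{lemma}\label{lm:cont}
For $\alpha>\alpha_c$, we have $z_0^\beta\to z_0^\alpha$ as $\beta\to\alpha$. Also, $z_0^\beta\to z_0^*$ as $\beta\downarrow\alpha_c$.
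\end{lemma}

\begin{proof}
Let $\alpha_c<\beta<\beta'$ and $\lambda'(\beta)<\theta<\lambda'(\beta')$. Letting $t\to\infty$ in $z_0^{\beta,-}\preceq z_0^{\beta',+}$ gives $z_0^\beta\preceq z_0^{\beta'}$ almost surely. In the same way, $z_0^*\preceq z_0^\beta$. By Proposition \ref{prop:key}(b),
\[\E\Bigl|\log\frac{z_n^\beta(0)}{z_n^\alpha(0)}\Bigr|=n|\lambda(\beta)-\lambda(\alpha)|\quad\text{and}\quad\E\Bigl|\log\frac{z_n^\beta(0)}{z_n^*(0)}\Bigr|=n(\lambda(\beta)-\lambda_c).\]
Now apply Proposition \ref{prop:key}(a) with $f=z_0^\beta$, and with $g=z_0^\alpha$ or $g=z_0^*$.
\end{proof}

Lemma \ref{lm:sandwich} gives no lower bound at the critical slope. The next lemma supplies one. We show that the smallest solution grows as fast as $z^*$, and then that it must converge to $z^*$.

\begin{lemma}\label{lm:wedge}
We have
\begin{equation}\label{wedgerate}
\P\bigl\{K_{0,t}(x_0,0)\ge e^{(\lambda_c-\e)t}\bigr\}\to1\quad\text{as $t\to\infty$, for every }\e>0.
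\end{equation}
Moreover, $\overline{K_{-t,0}(x_0,\cdot)}\to z_0^*$ as $t\to\infty$.
\end{lemma}

\begin{proof}
We first need a crude bound: for some $C$,
\begin{equation}\label{crude}
\P\Bigl\{\max_{m\le x\le Cm}K_{0,m}(x_0,x)\ge e^{-Cm}\Bigr\}\to1\quad\text{as }m\to\infty\text{ in }\N.
\end{equation}
On the lattice, bound $K_{0,m}(1,m)$ below by the weight of one path and use the law of large numbers. For the KPZ equation, let $\alpha=\alpha_c+2$, so that $z^\alpha$ has speed $\alpha\ge2$. With probability tending to one,
\[\int_m^{(\alpha+1)m}\bar z_{-m}^\alpha(x)K_{-m,0}(x,0)\,dx\ge\frac1{2z_{-m}^\alpha(0)}\ge1,\]
and $\bar z_{-m}^\alpha\le e^{Cm}$ on the range of integration. Since $K_{-m,0}(\cdot,0)$ has the law of $K_{0,m}(0,\cdot)$, this proves \eqref{crude}.

Now fix $\delta\in(0,1)$ and let $m=\lceil\delta t\rceil$. By \eqref{smallest}, the ratio $K_{0,m}(x_0,\cdot)/z_m^*$ is nonincreasing. With probability tending to one, $z_m^*\le e^{C'm}$ on $[0,Cm]$. Together with \eqref{crude}, this gives
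\[K_{0,m}(x_0,\cdot)\ge e^{-C''m}z_m^*\quad\text{on }[0,m],\]
with $C''$ independent of $\delta$. Since $z^*$ has speed at most $0$, with probability tending to one
\[K_{0,t}(x_0,0)\ge e^{-C''m}\int_{[0,m]}z_m^*(x)K_{m,t}(x,0)\,dx\ge\tfrac12e^{-C''m}z_t^*(0).\]
As $\delta$ is arbitrary, \eqref{wedgerate} follows from \eqref{twosided}.

For integers $k>-n$, let
\[d(n,k)=\log\frac{z_{k+1}^*(0)}{z_k^*(0)}-\log\frac{K_{-n,k+1}(x_0,0)}{K_{-n,k}(x_0,0)}.\]
By \eqref{smallest}, $K_{-n,k}(x_0,\cdot)\preceq K_{-n-1,k}(x_0,\cdot)\preceq z_k^*$. So by \eqref{wall}, $d(n,k)$ is nonnegative and nonincreasing in $n$. The limits $d(k)=\lim_nd(n,k)$ form a stationary nonnegative sequence, and
\[\sum_{k=1}^{N-1}d(k)\le\sum_{k=1}^{N-1}d(0,k)=\log\frac{z_N^*(0)}{K_{0,N}(x_0,0)}-\log\frac{z_1^*(0)}{K_{0,1}(x_0,0)}.\]
By \eqref{wedgerate}, the right side divided by $N$ tends to $0$ in probability. The ergodic theorem then gives $d(k)=0$ almost surely. Hence $K_{-n,k}(x_0,0)/K_{-n,0}(x_0,0)\to z_k^*(0)$ for every $k\in\N$. Proposition \ref{prop:key}(a), with $g=z_0^*$, gives the second claim along integer times. For other $t$, use $K_{-\lfloor t\rfloor,0}(x_0,\cdot)\preceq K_{-t,0}(x_0,\cdot)\preceq z_0^*$.
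\end{proof}

\section{Proof of Theorems \ref{thm:class}, \ref{thm:1f1s}, and \ref{thm:general}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:1f1s}]
Take the family $f_t=f$, so that $g_0=\overline{fK_{-t,0}}$.

(a) Let $\alpha=\alpha(v)$ and $\alpha_c<\beta<\alpha<\beta'$. By Lemmas \ref{lm:speed} and \ref{lm:sandwich}, $g_0$ lies between $z_0^\beta$ and $z_0^{\beta'}$ up to errors that tend to $0$. By Lemma \ref{lm:cont}, $g_0\to z_0^\alpha$. In particular, $\zeta^v=z_0^\alpha$ is a function of the noise up to time $0$.

(b) By \eqref{smallest} and \eqref{wall},
\[(fK_{-t,0})(0)\ge\frac{(fK_{-t,1-t})(0)}{K_{-t,1-t}(x_0,0)}\;K_{-t,0}(x_0,0).\]
The fraction is positive and its law does not depend on $t$. By \eqref{wedgerate}, Lemma \ref{lm:local} applies with $\alpha=\alpha_c$ and $\kappa=\lambda_c$. So the family has speed at most $\lambda'(\alpha_c)$. By Lemma \ref{lm:sandwich}, $\max(g_0-z_0^\beta,0)\to0$ for each $\beta>\alpha_c$. On the other side, \eqref{smallest} gives $g_0\ge\overline{K_{-t,0}(x_0,\cdot)}$. Lemmas \ref{lm:cont} and \ref{lm:wedge} now show that $g_0\to z_0^*$. Set $\zeta^{v_0}=z_0^*$.
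\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
Let $\mu$ be an ergodic invariant measure of the time-one chain, and let $z$ be a stationary solution with law $\mu$. We do not know in advance that $\mu$ has a slope. We show that it has a growth rate, and that the growth rate determines its speed. All times in this proof are integers.

By \eqref{smallest}, $K_{-n,0}(x_0,\cdot)\preceq z_0$ for all $n\in\N$. So Lemma \ref{lm:wedge} gives
\begin{equation}\label{above}
z_0^*\preceq z_0.
\end{equation}
By Proposition \ref{prop:key}(b) and the ergodic theorem, $n^{-1}\log\bigl(z_n(0)/z_n^*(0)\bigr)$ converges almost surely in $[0,\infty]$. Since $z^*$ is a function of the noise, the limit is an invariant function of the ergodic sequence $(\w_n,\bar z_n)$, and is constant. Thus \eqref{twosided} holds for $z$, with some $\Lambda\in[\lambda_c,\infty]$.\smallskip

{\sl If $\beta>\alpha_c$ and $\lambda(\beta)>\Lambda$, then $z$ has speed at most $\lambda'(\beta)$.} Let $\theta>\lambda'(\beta)$ and $s<T$. By \eqref{cross}, $z_s^{\beta,-}\preceq z_s^+$. By \eqref{wall},
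\[z_s^+(0)\,z_T^{\beta,-}(0)\le z_s^{\beta,-}(0)\,z_T^+(0)\le z_s^\beta(0)\,z_T(0).\]
As $t\to\infty$ we have $z_T^{\beta,-}(0)\to z_T^\beta(0)$, and as $T\to\infty$ we have $z_T(0)/z_T^\beta(0)\to0$, both in probability. Hence $z_s^+(0)\to0$ for every $s$.

To move away from the wall, note that $z_s\preceq z_s^+$ by \eqref{order}. So $z_s^+/z_s$ is nondecreasing. For $Y\in\X$ and an integer $k\ge Y+1$,
\[z_{s+k}^+(0)\ge\sup_{y\le Y}\frac{z_s^+(y)}{z_s(y)}\cdot\int_{x\ge Y}z_s(x)K_{s,s+k}(x,0)\,dx.\]
The integral is positive and does not depend on $t$. Thus $z_s^+\to0$.\smallskip

{\sl If $\beta>\alpha_c$ and $\lambda(\beta)<\Lambda$, then $z$ has speed at least $\lambda'(\beta)$.} Let $0<\theta<\lambda'(\beta)$ and $-T<s$. Now $z_{-T}^-\preceq z_{-T}^{\beta,+}$, and \eqref{wall} gives
\[z_s^-(0)\,z_{-T}^{\beta,+}(0)\le z_{-T}(0)\,z_s^\beta(0).\]
As $t\to\infty$ we have $z_{-T}^{\beta,+}(0)\to z_{-T}^\beta(0)$, and as $T\to\infty$ we have $z_{-T}(0)/z_{-T}^\beta(0)\to0$. Hence $z_s^-(0)\to0$. Since $z_s^-/z_s$ is nonincreasing, $z_s^-\to0$.\smallskip

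Recall that $\lambda$ and $\lambda'$ are continuous and strictly increasing. The two claims and Lemma \ref{lm:sandwich} show that for each $\beta>\alpha_c$, almost surely,
\[z_0\le z_0^\beta\ \text{ if }\lambda(\beta)>\Lambda,\qquad z_0\ge z_0^\beta\ \text{ if }\lambda(\beta)<\Lambda.\]
Since $z_0(1)<\infty$, Lemma \ref{lm:family}(d) rules out $\Lambda=\infty$. If $\Lambda=\lambda(\alpha)$ with $\alpha>\alpha_c$, then Lemma \ref{lm:cont} gives $z_0=z_0^\alpha$. If $\Lambda=\lambda_c$, then Lemma \ref{lm:cont} and \eqref{above} give $z_0=z_0^*$. So $\mu=\nu_v$ for some admissible $v$.

By the ergodic decomposition, every stationary measure is a mixture of the $\nu_v$. These measures are stationary by Lemma \ref{lm:BC}. They have distinct slopes, so the mixture is unique and they are exactly the extremal ones.
\end{proof}

For general weights there is no explicit family to compare with, and we obtain the order from coalescence. Let $z$ be a stationary solution of \eqref{rec}. Given $z$ and the weights, draw one arrow independently from each vertex $(t,y)$. If $y\ge1$, the arrow points to $(t,y-1)$ with probability
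\[\pi_t(y)=w_{t,y}z_t(y-1)/z_t(y),\]
and to $(t-1,y+1)$ otherwise. The arrow from $(t,0)$ points to $(t-1,1)$. Let $\gamma_t$ be the path that follows the arrows from $(t,0)$, and call $\{s\}\times\Z_+$ {\sl row} $s$. By \eqref{rec}, for $s<t$ the point at which $\gamma_t$ enters row $s$ has conditional law
\begin{equation}\label{entry}
Q_{s,t}(x)=z_s(x)K_{s,t}(x,0)/z_t(0).
\end{equation}

\begin{lemma}\label{lm:coal}
If $\E|\log z_0(1)|<\infty$, then almost surely any two of the paths $\gamma_t$ coalesce.
\end{lemma}

\begin{proof}
The variable $\log z_1(0)=\log w_{1,0}+\log z_0(1)$ is integrable. Call its mean $\Lambda$. By \eqref{rec},
\[0\le-\log\pi_0(y+1)\le\log\frac{z_1(y)}{z_0(y)}-\log w_{1,y}-\log w_{0,y+1}.\]
If $\log\bar z_0(y)$ is integrable, then by stationarity $\log\bigl(z_1(y)/z_0(y)\bigr)$ is integrable with mean $\Lambda$. The display then shows that $\log\bar z_0(y+1)$ is integrable. By induction,
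\[\sup_{y\ge1}\E[-\log\pi_0(y)]\le C<\infty.\]

Let $\delta$ be the probability that $\gamma_0$ and $\gamma_1$ never meet, and suppose $\delta>0$. Let $N_n$ and $N_n'$ be the numbers of distinct points at which $\gamma_1,\dots,\gamma_n$ enter rows $0$ and $-1$, respectively. The paths cannot cross without merging, so $\E[N_n]\ge\delta(n-1)$. The number of points at which $\gamma_0,\dots,\gamma_n$ enter row $-1$ is at most $N_n'+1$, and it has the law of $N_{n+1}\ge N_n$. Therefore
\begin{equation}\label{loss}
\E[N_n-N_n']\le1.
\end{equation}

The entry points $y_1<\dots<y_{N_n}$ in row $0$ lie in $[1,n]$. Given $z$ and the weights, they are independent of the arrows in row $0$. Let $M=2C/\delta$. Call an index $i<N_n$ good if $\prod_{y_i<y\le y_{i+1}}\pi_0(y)\ge e^{-M}$. At most $M^{-1}\sum_{y=1}^n(-\log\pi_0(y))$ indices are not good. If $i$ is good, then with conditional probability at least $e^{-M}$ the path that enters at $y_{i+1}$ reaches $(0,y_i)$. Each such event lowers the number of distinct paths by one. Hence
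\[\E[N_n-N_n']\ge e^{-M}\bigl(\delta(n-1)-1-\delta n/2\bigr).\]
For large $n$ this contradicts \eqref{loss}. So $\delta=0$, and the lemma follows by stationarity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $z$ and $z'$ be jointly stationary solutions whose laws are two such measures. Draw arrows for each of them. Let $X_n$ and $X_n'$ be the points at which the two paths from $(0,0)$ enter row $-n$.

By Lemma \ref{lm:coal}, for each $t\in\Z$ the total variation distance between $Q_{-n,t}$ and $Q_{-n,0}$ tends to $0$ as $n\to\infty$. Hence $Q_{-n,t}(X_n)/Q_{-n,0}(X_n)\to1$ in probability. By \eqref{entry}, this says that
\[\frac{K_{-n,t}(X_n,0)}{K_{-n,0}(X_n,0)}\to z_t(0),\quad\text{and likewise}\quad\frac{K_{-n,t}(X_n',0)}{K_{-n,0}(X_n',0)}\to z_t'(0).\]
Pass to a subsequence along which these limits hold almost surely for all $t$.

Either $X_n\le X_n'$ infinitely often along this subsequence, or $X_n'\le X_n$ infinitely often. When $X_n\le X_n'$, Lemma \ref{lm:kernel}(c) and \eqref{wall} give
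\[K_{-n,t}(X_n',0)\,K_{-n,t+1}(X_n,0)\le K_{-n,t}(X_n,0)\,K_{-n,t+1}(X_n',0).\]
It follows that, almost surely, the variables
\[D_t=\log\frac{z_{t+1}'(0)}{z_t'(0)}-\log\frac{z_{t+1}(0)}{z_t(0)},\quad t\in\Z,\]
are either all nonnegative or all nonpositive. Both solutions are ergodic and have the same growth rate $m+\E[\log w_{0,0}]$. So by the $L^1$ ergodic theorem,
\[\E|D_0|=\E\Bigl|\frac1n\sum_{t=0}^{n-1}D_t\Bigr|\longrightarrow0.\]
Thus $z_t(0)=z_t'(0)$ for all $t$, almost surely. Finally,
\[z_t(0)=\sum_{x=1}^tz_0(x)K_{0,t}(x,0)\quad\text{with}\quad K_{0,t}(t,0)>0,\]
and the same holds for $z'$. Induction on $t$ gives $z_0=z_0'$, so the two measures are equal.
\end{proof}

\end{document}
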